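# Optimal rates and the sharp moment threshold for nondivergence-form homogenization under finite range of dependence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $-A(x/\varepsilon):D^2u_\varepsilon=f$ for a continuous, positive definite, stationary random field $A$ with finite range of dependence. Huang and Ma obtained an unspecified algebraic rate when $\lambda_{\min}(A)^{-1}$ has $d$ moments. We show that no moment of $\lambda_{\min}(A)^{-1}$ is needed, and we find the optimal exponent. If $d\ge3$ and $(\operatorname{tr}A)^{-1}$ has $p\ge d/2$ moments, the equation homogenizes, and for smooth data the uniform error is $O(\varepsilon^{\min\{1,\,2-d/p\}})$ in $L^p(\mathbb P)$. The exponent and the threshold $d/2$ are sharp. For $d=2$ and $p>1$ the same holds with an arbitrarily small loss in the exponent.

## 1. Introduction

Let $d\ge2$, and let $A$ be a random continuous field of symmetric positive definite matrices on $\mathbb R^d$. Write $\mathcal F(V)=\sigma(A|_V)$, $Q_z=z+[0,1)^d$, and $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$. We always assume:

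- **(A1)** The law of $A$ is invariant under translations by $\mathbb Z^d$.
- **(A2)** For some $\ell<\infty$, $\mathcal F(V)$ and $\mathcal F(V')$ are independent whenever $\operatorname{dist}(V,V')>\ell$.

Our only other hypothesis is
$$\mathbb E\Big[\sup_{Q_0}(\operatorname{tr}A)^{-p}\Big]<\infty. \tag{M$_p$}$$

For a constant matrix $\bar A$ and symmetric $S$, the cell problem and cell error are
$$-A:D^2w_{S,R}=(A-\bar A):S\ \text{ in }B_R,\qquad w_{S,R}|_{\partial B_R}=0,\qquad X_R=R^{-2}\sup_{|S|\le1}\sup_{B_R}|w_{S,R}|.$$
For a bounded Lipschitz domain $U$ and a deterministic $u\in C^{2,\gamma}(\overline U)$, $0<\gamma\le1$, let $u_\varepsilon$ solve
$$A(x/\varepsilon):D^2u_\varepsilon=\bar A:D^2u\ \text{ in }U,\qquad u_\varepsilon=u\ \text{ on }\partial U.$$
Thus $u$ solves the homogenized problem with the same data as $u_\varepsilon$.

### Previous results

*Degenerate coefficients.* Armstrong and Smart [AS1] proved qualitative homogenization when $A\le I$ and $\mathbb E\sup_{B_1}\lambda_{\min}(A)^{-d}<\infty$. They showed by a nonlinear example that the exponent $d$ is sharp for general equations.

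Huang and Ma [HM, Theorem 1.2] assume the same bounds, $\mathbb R^d$-stationarity, (A2) and a uniform continuity condition. They prove $\mathbb P(X_R>CR^{-\delta})\le CR^{-\delta'}$, and an analogous Dirichlet estimate, for some unspecified $\delta,\delta'>0$. This is the best quantitative result I know of for degenerate $A$. For balanced i.i.d. lattice walks, invariance principles and a weak form of quantitative homogenization hold without moment assumptions [GZ, BD, BCDG].

*Uniformly elliptic coefficients.* Under (A1)–(A2), an algebraic rate with a small exponent is due to Armstrong and Smart [AS2]; see also [AFL], where optimal rates are left to future work. The known optimal rates all require an Efron–Stein inequality:

- Armstrong and Lin [AL] obtained optimal corrector bounds, and stationary correctors for $d\ge5$, assuming a product structure. They asked whether a renormalization approach is possible.
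- Guo and Tran [GuT] obtained the rate $\varepsilon$ in i.i.d. lattice environments, with logarithms if $d=2$.
- Guo, Sprekeler and Tran [GST] improved this using the reflection symmetry of i.i.d. laws. They describe $\varepsilon$ as the expected optimal rate under finite range of dependence.

In periodic media the rate $\varepsilon$ is generically optimal [GTY].

### New results

Set $\alpha_p=d\min\{\frac12,1-\frac1p\}$.

**Theorem 1.** *Assume (A1), (A2) and (M$_p$), where $p\ge d/2$ and $1<p<\infty$. There is a unique deterministic symmetric matrix $\bar A$ for which $X_R\to0$ in probability, and it is positive definite. Let $0\le\beta\le2-d/p$ and $\beta<\alpha_p$.*

*(a) For $R\ge1$, $\|X_R\|_p\le CR^{-\beta}$.*

*(b) If also $\beta\le\gamma$, then for $0<\varepsilon\le1$,*
$$\Big\|\sup_U|u_\varepsilon-u|\Big\|_p\le C\varepsilon^\beta\|D^2u\|_{C^{0,\gamma}(\overline U)}.$$
*For $d\ge3$ the choice $\beta=\min\{\gamma,2-d/p\}$ is always allowed.*

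*(c) The left sides in (a) and (b) tend to zero also at the endpoint $p=d/2$, $d\ge3$.*

*(d) If $d\ge5$, then for each $S$ the equation $-A:D^2\phi=(A-\bar A):S$ has a $\mathbb Z^d$-stationary solution on $\mathbb R^d$ with $\sup_{Q_0}|\phi|\in L^p(\mathbb P)$.*

*The constants depend only on the law of $A$ and on $p,\beta,\gamma,U$.*

The hypotheses of [HM] imply (M$_d$). Markov's inequality and the Schauder estimate for $\bar A$ therefore give the following.

**Corollary 2.** *Assume the hypotheses of [HM, Theorem 1.2], with a $C^{2,\gamma}$ domain, source $f$, boundary data $g$ and $0<\gamma<1$. For all $d\ge2$ and $t>0$,*
$$\mathbb P\Big(\sup_U|u_\varepsilon-u|>t\,\varepsilon^\gamma(\|f\|_{C^{0,\gamma}}+\|g\|_{C^{2,\gamma}})\Big)\le Ct^{-d}.$$
*For $d\ge3$, also $\mathbb P(X_R>tR^{-1})\le Ct^{-d}$. For $d=2$ this holds with $R^{-\beta}$ in place of $R^{-1}$, for every $\beta<1$.*

For uniformly elliptic $A$, $d\ge3$ and $u\in C^{2,1}$, Theorem 1 gives the rate $O(\varepsilon)$ in every $L^p(\mathbb P)$. To my knowledge, this and (d) are new under (A1)–(A2) even in that case. For equations with zero source the same rate holds with no moment assumption at all, since one may replace $A$ by $A/\operatorname{tr}A$.

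**Proposition 3 (sharpness).** *Under (A1), (A2) and (M$_p$), estimate (a) fails in general if $\beta>\min\{2-d/p,d/2\}$, and (b) fails in general if $\beta>\min\{2-d/p,\gamma\}$. For $p<d/2$, $X_R$ need not tend to zero in probability for any positive definite $\bar A$. The exponent $1$ for $X_R$ in Corollary 2 cannot be increased.*

We do not treat the borderline $\beta=\alpha_p$. We also obtain moments only, rather than the exponential-type tails of [AS2, AL].

### Method

Put
$$h=(\operatorname{tr}A)^{-1},\qquad a=hA,\qquad L=a:D^2.$$
Then $\operatorname{tr}a=1$, so $L|x|^2=2$. We write a random source $f$ with dependence range $r$ exactly as $f=f'+c-L\phi$. Here $c$ is deterministic, and $f'$ has range $Mr$ and is smaller than $f$ by the factor $CM^{-\alpha_p}$ typical of averages of independent variables. The ratio $M$ is fixed, so only qualitative homogenization is needed as input. Iteration then yields every exponent below $\alpha_p$.

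Renormalization was developed for divergence-form equations in [AKM, GO]. The trace normalization and the treatment of degenerate regions through percolation and contact slopes follow [GZ, BCDG, HM]. Lemma 9 adapts an idea of Mooney [Mo]. No result of these papers is used in the proofs.

## 2. Preliminaries

A function is *regular* if it lies in $W^{2,2d}_{\rm loc}$; it is then $C^1$. Equations hold almost everywhere, and suprema are essential suprema.

In each realization, $a$ is uniformly continuous and uniformly elliptic on bounded sets. We use the following facts from [GT, Chapter 9].

- The weak and strong maximum principles hold for regular functions.
- Let $V\ge0$ be bounded. On a bounded Lipschitz domain, the Dirichlet problem for $V-L$ with bounded source and continuous boundary data has a unique regular solution continuous up to the boundary. On a ball with zero boundary data, it lies in $W^{2,2d}$ of the ball.
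- Interior $W^{2,2d}$ estimates hold. Their constants depend on the realization, and we use them only qualitatively.
- If $a\ge\kappa I$ and $v\ge0$ in $B_{2t}$, the Krylov–Safonov Harnack inequality holds:
$$\sup_{B_t}v\le C(d,\kappa)\Big(\inf_{B_t}v+t^2\sup_{B_{2t}}|Lv|\Big).\tag{1}$$

All random fields below are built from such solutions by explicit formulas and countable limits, and are measurable. A field is *stationary* if it is covariant under $\mathbb Z^d$-translations of $A$. It is *$r$-local* if its restriction to each bounded set $V$ is $\mathcal F(V+B_r)$-measurable. By (A2), the law is ergodic.

A *tilt* is a probability measure $\mathbb P'$ whose density with respect to $\mathbb P$ is $\mathcal F(Q_y)$-measurable for some $y\in\mathbb Z^d$. Events $E_r$ hold *with overwhelming probability* (w.o.p.) if
$$\sup_{\text{tilts }\mathbb P'}\mathbb P'(E_r^c)\le C_Nr^{-N}\qquad\text{for every }N.$$
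This property survives intersecting polynomially many integer translates. Tilts play the role of the weighted lattice-animal bound in [HM]: they let us work at the exact moment $p$.

**Lemma 4.** *Let $Y=Y^{(r)}$ be $\mathcal F(B_{r^{1/4}})$-measurable with $0\le Y\le r^{1/4}$ for large $r$, and let $Y_z$ be its translates. For fixed $\delta>0$, w.o.p.*
$$\sum_{z\in\mathbb Z^d\cap B_{5r}}Y_z\le C_dr^d(\mathbb EY+\delta).$$

*Proof.* Consider a tilt at $Q_y$. The terms with $\operatorname{dist}(z,Q_y)\le r^{1/4}+\ell$ contribute at most $Cr^{(d+1)/4}=o(r^d)$. The other terms have the same joint law as under $\mathbb P$.

Under $\mathbb P$, split the full sum into $O(r^{d/4})$ residue classes, each containing $\asymp r^{3d/4}$ independent terms. By Hoeffding's inequality, a class average exceeds $\mathbb EY+\delta$ with probability at most $\exp(-c\delta^2r^{3d/4-1/2})$. ∎

Call $z\in\mathbb Z^d$ *good* if $a\ge\kappa I$ on $z+[-2,3]^d$, and *bad* otherwise. Lattice paths have steps of $\ell^\infty$-length one. Let $n_z$ be the least $n\ge1$ such that no path of bad sites joins $z$ to $\{y:|y-z|_\infty=n\}$. Put $J_z=\sqrt d\,(n_z+4)$.

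**Lemma 5.** *For a sufficiently small $\kappa>0$, fixed from now on, $J_0$ has all moments, and w.o.p.*
$$\sum_{z\in\mathbb Z^d\cap B_{5r}}J_z^{8d}\le Cr^d.\tag{2}$$

*Proof.* Given $\pi_0\in(0,1)$, continuity and positivity of $a$ let us choose $\kappa$ so that a site is bad with probability at most $\pi_0$. A self-avoiding path of $n$ sites contains at least $cn-C$ sites whose boxes are more than $\ell$ away from each other and from a given cube $Q_y$. Hence, for small $\pi_0$ and every tilt,
$$\mathbb P'(n_z>n)\le3^{dn}\pi_0^{cn-C}\le C'e^{-n}.$$
So w.o.p. every $J_z$ in (2) is at most $t=r^{1/(32d)}$. Since $J_0\wedge t$ is $\mathcal F(B_{Ct})$-measurable, Lemma 4 applies to $(J_0\wedge t)^{8d}$. ∎

## 3. Contact-set estimates

For regular $u$ and $\lambda\ge0$, write
$$P_x(y)=u(x)+\nabla u(x)\cdot(y-x)-\tfrac\lambda2|y-x|^2.$$

**Lemma 6.** *There is $c_0\in(0,1)$ with the following property. Let $x\in Q_z$, $|x'-x|\le c_0$, $D=B_{J_z}(x)$ and $b\ge0$. Suppose $Lu\le b$ in $D$ and $u\ge\max\{P_x,P_{x'}\}$ on $\overline D$. Then*
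$$|\nabla u(x')+\lambda x'-\nabla u(x)-\lambda x|\le C(\lambda+b)J_z^2.$$

*Proof.* Write the vector on the left as $te$, with $t\ge0$ and $|e|=1$. Set $l(y)=e\cdot(y-x)$. Let $W$ solve $LW=0$ in $D$ with boundary values $|l|$. By comparison, $W\ge|l|$.

We first bound $W(x)$ from below. Fix $\sigma>0$. By the minimum principle, the component of $\{W<W(x)+\sigma\}$ containing $x$ is not compactly contained in $D$. It therefore contains a curve from $x$ to a point at distance more than $\sqrt d(n_z+3)$ from $x$.

By the definition of $n_z$, this curve meets $\overline{Q_{z'}}$ at some point $y$, where $z'$ is good and $|z'-z|_\infty\le n_z$. Then $B_2(y)\subset D$, and (1) gives
$$1\le\sup_{B_1(y)}|l|\le\sup_{B_1(y)}W\le C(d,\kappa)(W(x)+\sigma).$$
Thus $W(x)\ge4c_0$, where $c_0=1/(4C(d,\kappa))$.

Now let $v=u-P_x\ge0$. The affine function $P_{x'}-P_x$ has gradient $te$, lies below $v$, and is nonnegative at $x'$. Hence $v\ge t(l_+-c_0)$. Since $Lv\le\lambda+b$, comparison yields
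$$v+\tfrac12(\lambda+b)(J_z^2-|\cdot-x|^2)\ge t\big(\tfrac12(W+l)-c_0\big)\quad\text{in }D.$$
Evaluating at $x$ gives $tc_0\le(\lambda+b)J_z^2/2$. ∎

Divide each $Q_z$ into a fixed number of subcubes of diameter at most $c_0$, called *tiles*. At scale $r$, define the seminorm
$$\langle F\rangle_V=\Big(r^{-d}\sum_{z\in\mathbb Z^d}\sup_{Q_z}|F1_V|^{2d}\Big)^{1/(2d)}.$$

**Lemma 7 (ABP estimate).** *W.o.p. the following holds. If $u$ is regular near $\overline{B_{2r}}$, $u\ge0$ on $\overline{B_{2r}}\setminus B_r$, and $Lu\le F$ in $B_{2r}$, then $u\ge-Cr^2\langle F\rangle_{B_{2r}}$ in $B_r$.*

*Proof.* Assume (2). For large $r$ it implies $J_z<r$ for $z\in B_{5r}$. Suppose $m=-\min_{\overline{B_{2r}}}u>0$. For $|\xi|<m/(4r)$, the minimum of $u-\xi\cdot x$ over $\overline{B_{2r}}$ is attained in $B_r$.

Let $F_z=\sup_{Q_z}|F1_{B_{2r}}|$. By Lemma 6 with $\lambda=0$, the slopes $\xi$ having a minimizer in a given tile of $Q_z$ form a set of diameter at most $CJ_z^2\max_{|y|\le2J_z}F_{z+y}$. Comparing volumes,
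$$(m/r)^d\le C\sum_{z\in B_{5r}}\sum_{|y|\le2J_z}J_z^{2d}F_{z+y}^d\le C\sum_{y\in\mathbb Z^d}(1+|y|)^{-2d}\sum_{z\in B_{5r}}J_z^{4d}F_{z+y}^d.$$
By Cauchy–Schwarz and (2), the right side is at most $Cr^d\langle F\rangle_{B_{2r}}^d$. ∎

**Lemma 8.** *Let $F(x)$ be a positive continuous function of $A(x)$. There is $c_F>0$ such that, w.o.p., every regular $v\ge0$ on $B_{3r}$ with $-Lv\ge F-E$ satisfies*
$$v(0)\ge r^2\big(c_F-C\langle E\rangle_{B_{2r}}\big).$$

*Proof.* For $t>0$, the function $u=v-\frac t2(r^2-|x|^2)$ is nonnegative outside $B_r$ and satisfies $Lu\le t1_{\{F<t\}}+E$. By Lemma 4, for small fixed $t$ we have $C\langle1_{\{F<t\}}\rangle_{B_{2r}}\le1/4$ w.o.p. Lemma 7 gives the claim with $c_F=t/4$. ∎

For $u$ regular on $\mathbb R^d$, let $\mathcal C_\lambda$ be the set of $x$ such that $u\ge P_x$ on all of $\mathbb R^d$. These sets are closed and increase with $\lambda$.

Suppose $|u|\le1$ and $\lambda>0$. Maximizing $P_x$ shows that $|\nabla u|\le2\sqrt\lambda$ on $\mathcal C_\lambda$. Hence, for $x,x'\in\mathcal C_\lambda$,
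$$|u(x)-u(x')|\le\min\big\{2,\ 2\sqrt\lambda|x-x'|+\tfrac\lambda2|x-x'|^2\big\}\le3\sqrt\lambda\,|x-x'|.\tag{3}$$

The next lemma replaces the large-scale Hölder estimate.

**Lemma 9.** *For each $\delta>0$ there is $\Lambda$ such that the following holds w.o.p. For every regular $u$ on $\mathbb R^d$ with $|u|\le1$ and $|Lu|\le r^{-2}$, there is a $(\Lambda/r)$-Lipschitz function $\tilde u$ with $|\tilde u|\le1$ and $\langle u-\tilde u\rangle_{B_r}\le\delta$.*

*Proof.* Fix a large integer $n$ and assume (2).

*Step 1: choice of $\lambda$.* There are $O(r^d)$ tiles meeting $B_{4r}$. By the pigeonhole principle, there is $\lambda=2^kr^{-2}$ with $0\le k<n$ such that at most $Cr^d/n$ of them meet $\mathcal C_{2\lambda}$ but not $\mathcal C_\lambda$.

Call a tile meeting $B_{4r}$ *exceptional* if it is one of these, or if its cube $Q_z$ has $J_z>n$. By (2) and Cauchy–Schwarz, the sum of $J_z^{2d}$ over exceptional tiles is at most $Cr^dn^{-1/2}$.

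*Step 2: most points are close to $\mathcal C_\lambda$.* Let $\Gamma$ be the convex envelope of $v=u+\frac\lambda2|x|^2$, so that $v-2\le\Gamma\le v$. The map $\pi=(\partial\Gamma+\lambda\,\mathrm{Id})^{-1}$ is defined on all of $\mathbb R^d$ and is $\lambda^{-1}$-Lipschitz. Set
$$\Psi(x)=\pi(\nabla u(x)+2\lambda x).$$
This map has three properties.

1. $\Psi(x)=x$ on $\mathcal C_\lambda$, because $\nabla v(x)\in\partial\Gamma(x)$ there.
2. For each tile $\tau\subset Q_z$, the set $\Psi(\tau\cap\mathcal C_{2\lambda})$ has diameter at most $CJ_z^2$. This follows from Lemma 6, since $Lu\le\lambda$.
3. $B_{2r}\subset\Psi(\mathcal C_{2\lambda}\cap B_{4r})$.

To prove the third, take $x_0\in B_{2r}$ and $\xi\in\partial\Gamma(x_0)$. Let $x_1$ minimize $v(x)-\xi\cdot x+\frac\lambda2|x-x_0|^2$. Then $x_1\in\mathcal C_{2\lambda}$ and $\nabla u(x_1)+2\lambda x_1=\xi+\lambda x_0$, so $\Psi(x_1)=x_0$. Also
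$$v(x_1)-\xi\cdot x_1\ge\Gamma(x_0)-\xi\cdot x_0\ge v(x_0)-\xi\cdot x_0-2.$$
Minimality now gives $|x_1-x_0|\le2/\sqrt\lambda\le2r$.

Let $Z$ be the union of the sets $\Psi(\tau\cap\mathcal C_{2\lambda})$ over exceptional tiles $\tau$. Then $|Z|\le Cr^dn^{-1/2}$. By properties 1–3, every point of $B_{2r}\setminus Z$ lies within $Cn^2$ of $\mathcal C_\lambda$. Thus, with $t=C'n^2$, all but $Cr^dn^{-1/2}$ of the cubes $Q_z$ meeting $B_r$ lie in a ball $B_t(x)$ with $x\in\mathcal C_\lambda$.

*Step 3: conclusion.* Choose $\kappa'=\kappa'(n)$ so that $a\ge\kappa'I$ on $B_{3t}$ with probability at least $1-1/n$. By Lemma 4, w.o.p. we have $a\ge\kappa'I$ on $B_{3t}(z)$ for all but $Cr^d/n$ of the cubes under consideration.

For each remaining cube, apply (1) to $u-P_x\ge0$, which vanishes at $x$. This gives $u-P_x\le C_n\lambda$ on $B_t(x)$. Since $\lambda\le2^nr^{-2}$ and $|\nabla u(x)|\le2\sqrt\lambda$, we obtain $|u-u(x)|\le C_n/r$ on $Q_z$.

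By (3), $u|_{\mathcal C_\lambda}$ has a $3\sqrt\lambda$-Lipschitz extension $\tilde u$ with $|\tilde u|\le1$. On the remaining cubes $|u-\tilde u|\le C_n/r$. Therefore
$$\langle u-\tilde u\rangle_{B_r}^{2d}\le Cn^{-1/2}+C_nr^{-2d}.$$
Choose $n$ large, then $r$ large. Neither of the two events used depends on $u$. ∎

**Lemma 10.** *A bounded, stationary, regular field $u$ with $Lu=0$ is almost surely equal to a deterministic constant.*

*Proof.* Assume $|u|\le1$, and let $\lambda>0$. For any $y$, a minimizer $x$ of $u+\frac\lambda2|\cdot-y|^2$ lies in $\mathcal C_\lambda$. It satisfies $y=x+\nabla u(x)/\lambda$ and $|x-y|\le2/\sqrt\lambda$. Lemma 6 with $b=0$ therefore gives, for $r>2/\sqrt\lambda+\sqrt d$,
$$|B_r|\le C\sum_{z\in B_{2r}}J_z^{2d}\,1\{\overline{Q_z}\cap\mathcal C_\lambda\ne\emptyset\}.$$
Taking expectations and using Cauchy–Schwarz, we get $\mathbb P(\overline{Q_0}\cap\mathcal C_\lambda\ne\emptyset)\ge c>0$, uniformly in $\lambda$.

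Let $\lambda\downarrow0$. By compactness, with probability at least $c$ some point lies in every $\mathcal C_\lambda$. Such a point is a global minimum of $u$, so $u$ is then constant by the strong maximum principle. Ergodicity finishes the proof. ∎

## 4. An exactly local smoothing operator

Let $r\ge2\sqrt d$ and $\mu\ge0$. Set
$$\rho(x)=(1-|x|^2/r^2)_+,\qquad V=49r^{-2}\rho^{-2}\ \text{ in }B_r.$$
Since $\operatorname{tr}a=1$, we have $L\rho^4\le48r^{-2}\rho^2$. Hence
$$(\mu+V-L)\rho^4\ge(\mu+r^{-2})\rho^4\quad\text{in }B_r.$$
Note also that $4\rho^4\ge1$ on $\overline{B_{r/2}}$.

Let $F$ be bounded and vanish outside $B_{r/2}$. Solve $(\mu+V-L)\varphi=F$ with zero boundary data in $B_{r'}$, and let $r'\uparrow r$. Comparison and interior estimates give a solution in $B_r$ with
$$|\varphi|\le\frac{4r^2\rho^4}{1+\mu r^2}\sup|F|.\tag{4}$$
It is the unique solution vanishing on $\partial B_r$. It is linear in $F$, and nonnegative if $F$ is. Comparison in the annulus $B_r\setminus B_{r/2}$ also gives
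$$|\varphi|\le4\rho^4\sup|\varphi|.\tag{5}$$

By (4), $V\varphi$ and $L\varphi$ are bounded. So $\varphi\in W^{2,2d}(B_r)$, and (4) forces $\nabla\varphi=0$ on $\partial B_r$. Extend $\varphi$ and $V\varphi$ by zero. Then $\varphi$ is regular and its equation holds on all of $\mathbb R^d$.

Let $N=\lfloor r/(2\sqrt d)\rfloor$. For locally bounded $f$ and $z\in\mathbb Z^d$, carry out this construction in $B_r(z)$ with $F=f1_{z+[0,N)^d}$, obtaining $V_z$ and $\varphi_z$. Define
$$\Phi_r^\mu f=N^{-d}\sum_z\varphi_z,\qquad T_r^\mu f=N^{-d}\sum_zV_z\varphi_z.$$
Each point lies in exactly $N^d$ of the cubes $z+[0,N)^d$ and in at most $CN^d$ of the balls $B_r(z)$. Thus
$$f=T_r^\mu f+(\mu-L)\Phi_r^\mu f,\qquad |T_r^\mu f(x)|+r^{-2}|\Phi_r^\mu f(x)|\le\frac{C}{1+\mu r^2}\sup_{B_{2r}(x)}|f|.\tag{6}$$
Both operators are linear and preserve stationarity. Their values at $x$ depend only on $A$ and $f$ in $B_{2r}(x)$. We omit $\mu$ when $\mu=0$.

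**Lemma 11.** *Let $\eta\in C_c^\infty(B_1)$ be a probability density, and put $\eta_t=t^{-d}\eta(\cdot/t)$. For each $\delta>0$ there is $\theta\in(0,1)$ such that, for each fixed $M$, the following holds w.o.p. For all $x\in B_{Mr}$ and all locally bounded $f$,*
$$|T_rf(x)|\le C\langle f\rangle_{B_{2r}(x)},\tag{7}$$
$$\langle T_rf-\eta_{\theta r}*T_rf\rangle_{B_{2r}(x)}\le\delta\sup_{B_{5r}(x)}|f|.\tag{8}$$
*The constant $C$ does not depend on $\delta$ or $M$.*

*Proof.* Each estimate involves at most $CN^d$ terms of the sum defining $T_r$. By a union bound over centers, it suffices to treat a single term $G=V\varphi$.

Split $F=F_+-F_-$. The corresponding solutions satisfy $\varphi_\pm\ge0$ and $L(-\varphi_\pm)\le F_\pm$. Lemma 7 gives $\sup|\varphi|\le Cr^2\langle F\rangle_{\mathbb R^d}$. Then (5) gives $|G|\le C\langle F\rangle_{\mathbb R^d}$, which proves (7).

For (8), let $|F|\le1$. By (4), $|G|\le C\rho^2$, $|\varphi|\le4r^2$ and $|L\varphi|\le C$. For large $m$, let $W=\min\{r^2V,m\}$, extended by $m$ outside $B_r$. This function is $(C_m/r)$-Lipschitz. Inside $B_r$, it differs from $r^2V$ only where $\rho^2\le49/m$. Hence $|G-r^{-2}W\varphi|\le C/m$.

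Apply Lemma 9 to $\varphi/(Cr^2)$, at scale $3r$ and with tolerance $m^{-2}$. We obtain $G=\tilde G+E$, where $\tilde G$ is $(C_m/r)$-Lipschitz and $\langle E\rangle_{B_{3r}}\le C/m$.

Translations change $\langle\cdot\rangle_{\mathbb R^d}$ by at most a dimensional factor. By Minkowski's inequality, convolution with $\eta_{\theta r}$ increases it by at most the same factor. Since $G-\eta_{\theta r}*G$ vanishes outside $B_{2r}$,
$$\langle G-\eta_{\theta r}*G\rangle_{\mathbb R^d}\le C_m\theta+C/m.$$
Choose $m$ large, then $\theta$ small. ∎

The next lemma is all the qualitative homogenization we need.

**Lemma 12.** *There is a deterministic positive definite matrix $a_*$ with the following property. For every $\delta>0$ there is a stationary, regular, symmetric-matrix-valued field $\chi$ such that:*

- *$\chi$ is $t$-local for some $t<\infty$;*
- *$\chi$, $\nabla\chi$ and $L\chi$ are bounded by a deterministic constant;*
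- *the error $\mathsf e=a-a_*+L\chi$ satisfies $\langle\mathsf e\rangle_{B_{3r}}\le\delta$ w.o.p.*

*Proof.* Let $f$ be an entry of $a$. For large integers $j$, set $\chi_j=\Phi_j^{1/j}f$ and $v_j=\chi_j/j$. By (6),
$$|v_j|\le C,\qquad|f+L\chi_j-v_j|\le C/j,\qquad|Lv_j|\le C/j.$$
By weak compactness and Mazur's lemma, there are finite convex combinations of $\{v_j:j\ge n\}$ that converge in $L^2(\Omega\times Q_0)$ as $n\to\infty$. By stationarity, a subsequence converges almost surely in $L^2_{\rm loc}(\mathbb R^d)$.

Interior estimates make this convergence locally uniform. The limit is bounded, stationary, regular and $L$-harmonic, so by Lemma 10 it is a constant $f_*$. By dominated convergence, the corresponding combinations $\chi$ of the $\chi_j$ make
$$\mathbb E\sup_{Q_0}|f-f_*+L\chi|^{2d}\tag{9}$$
arbitrarily small.

Such a $\chi$ is a sum $\sum_z\chi^z$ of the translates of one regular random function $\chi^0$. This function is supported in a fixed ball and is determined by $A$ there. Both $\chi^0$ and $L\chi^0$ have deterministic bounds.

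Replace each $\chi^z$ by $\chi^z1\{\sup|\nabla\chi^z|\le b\}$. This gives a deterministic gradient bound. By dominated convergence it changes (9) arbitrarily little if $b$ is large. Do this for every entry, and let $a_*$ be the matrix of the constants $f_*$. Lemma 4 then gives the bound on $\langle\mathsf e\rangle_{B_{3r}}$.

Finally, suppose $\xi\cdot a_*\xi\le0$ for a unit vector $\xi$. The bounded nonnegative function $v=\xi\cdot\chi\xi+\|\chi\|_{L^\infty}$ satisfies $-Lv\ge\xi\cdot a\xi-|\mathsf e|$. For small $\delta$, this contradicts Lemma 8 as $r\to\infty$. ∎

## 5. Renormalization

Fix $p\in(1,\infty)$. For a random field $f$, not necessarily stationary, set
$$N_r(f)=\sup_{y\in\mathbb Z^d}\Big\|\sup_{B_r(y)}|f|\Big\|_p.$$
Covering by balls of radius $r\ge2\sqrt d$ gives, for $t\ge1$,
$$\Big\|\sup_{B_{tr}(y)}|f|\Big\|_p\le Ct^{d/p}N_r(f).\tag{10}$$

### One step

Fix a probability density $\eta\in C_c^\infty(B_1)$ that is a function of $x\cdot a_*^{-1}x$. Given $M\ge10$, make the following choices in order.

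1. Put $\delta=M^{-2d}$, and take $\theta$ from Lemma 11.
2. Take $K\in C_c^\infty(B_{M/2})$ with $-a_*:D^2K=\eta_\theta-\eta_{M/2}$. Such a $K$ exists by Newton's theorem: after a linear change of variables, the right side is radial with integral zero.
3. Take $\chi$ from Lemma 12 with tolerance $\delta/\|D^2K\|_{L^1}$.
4. Take $r_0\ge\max\{M^d,\ell\}$ so large that $\chi$ is $r_0$-local and the constant in (15) below satisfies $C_M/r_0\le\delta$.

None of these choices depends on $p$. In this subsection, constants written $C$ or $C_1$ are independent of $M$.

For $r\ge r_0$, put $R=Mr$, $s=R/2$ and $K_r=r^{2-d}K(\cdot/r)$. Given an $r$-local field $f$ with $N_r(f)<\infty$, define
$$g=T_rf,\qquad c=1_{Q_0}*\eta_s*\mathbb Eg,\qquad\psi=K_r*g,\qquad\tilde\psi=\psi+\chi:D^2\psi,$$
$$\tilde g=g+L\tilde\psi-c,\qquad f'=T_r\tilde g,\qquad\phi=\Phi_rf+\tilde\psi+\Phi_r\tilde g.$$
The map $f\mapsto(f',c,\phi)$ is linear, $c$ is a deterministic function, and $\phi$ is regular. By (6),
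$$f=f'+c-L\phi.\tag{11}$$
We record three further properties.

- The field $g$ is $3r$-local. The field $f'$ is $(5r+s)$-local, hence $R$-local.
- If $f=0$ on $B_R(x)$ in every realization, then $f'(x)=c(x)=0$.
- If $f$ is stationary, then $\mathbb Eg$ is periodic. In that case $c$ is constant, and $f'$ and $\phi$ are stationary.

**Proposition 13.** *In every realization and for every $x$,*
$$|c(x)|+|f'(x)|+r^{-2}|\phi(x)|\le C_M\Big(\sup_{B_R(x)}|f|+N_r(f)\Big).\tag{12}$$
*Moreover, there are events $E_r$, not depending on $f$ and holding w.o.p., whose translates $E_r(y)$ satisfy*
$$N_R(f')\le C_1M^{-\alpha_p}N_r(f)+C_M\sup_{y\in\mathbb Z^d}\Big\|1_{E_r(y)^c}\sup_{B_{2R}(y)}|f|\Big\|_p.\tag{13}$$

*Proof.* By (6) and (10), $\sup|\mathbb Eg|\le N_r(g)\le CN_r(f)$. Also
$$a_*:D^2\psi=\eta_s*g-\eta_{\theta r}*g,\qquad|D^j\psi(x)|\le r^{2-j}\|D^jK\|_{L^1}\sup_{B_s(x)}|g|.$$
Put $H=\eta_s*g-c$. The product rule gives
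$$\tilde g=H+(g-\eta_{\theta r}*g)+\mathsf e:D^2\psi+\mathcal R,\tag{14}$$
where
$$\mathcal R=\sum_{i,j}\big(2a\nabla\chi_{ij}\cdot\nabla\partial_{ij}\psi+\chi_{ij}L\partial_{ij}\psi\big),\qquad|\mathcal R(x)|\le\frac{C_M}r\sup_{B_s(x)}|g|.\tag{15}$$
Since $\mathsf e$ is bounded, these formulas and (6) prove (12).

Let $E_r$ be the event that (7), (8) and $\langle\mathsf e\rangle_{B_{2r}(x)}\le\delta/\|D^2K\|_{L^1}$ hold for all $x\in B_R$. It holds w.o.p., by Lemmas 11 and 12 and a union bound. On $E_r(y)$, for $x\in B_R(y)$, (14) yields
$$\langle\tilde g-H\rangle_{B_{2r}(x)}\le C\delta\sup_{B_R(x)}|f|.$$
Estimate $T_rH$ by (6). Estimate $T_r(\tilde g-H)$ by (7) on $E_r(y)$, and by (6) off it. This gives
$$\sup_{B_R(y)}|f'|\le C\sup_{B_{2R}(y)}|H|+\big(C\delta+C_M1_{E_r(y)^c}\big)\sup_{B_{2R}(y)}|f|.$$
By (10), the term containing $\delta$ has norm at most $CM^{-d}N_r(f)$. Since $\alpha_p\le d$, it remains to prove
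$$\Big\|\sup_{B_{2R}(y)}|H|\Big\|_p\le CM^{-\alpha_p}N_r(f).\tag{16}$$

The deterministic part of $H$ satisfies
$$|\eta_s*\mathbb Eg-c|\le C\sup|\nabla\eta_s*\mathbb Eg|\le Cs^{-1}N_r(f)\le CM^{-d}N_r(f).$$
The random part is $H_1=\eta_s*(g-\mathbb Eg)$. Fix $x$ and $0\le j\le d+1$, and split the integral defining $R^jD^jH_1(x)$ over cubes of side $r$. There are at most $CM^d$ terms, each centered and of norm at most $CM^{-d}N_r(f)$. Since $g$ is $3r$-local and $r\ge\ell$, they fall into $C_d$ families of independent variables.

For independent centered variables, the Marcinkiewicz–Zygmund inequality gives
$$\Big\|\sum_{i=1}^nY_i\Big\|_p\le C_pn^{\max\{1/2,1/p\}}\max_i\|Y_i\|_p.$$
Hence $\|R^jD^jH_1(x)\|_p\le CM^{-\alpha_p}N_r(f)$. The Sobolev inequality
$$\sup_{B_{2R}(y)}|H_1|\le C\sum_{j=0}^{d+1}R^{j-d}\int_{B_{2R}(y)}|D^jH_1|$$
and Minkowski's inequality now prove (16). ∎

### Iteration

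A *source* is a random field $F$ such that each $F|_{Q_z}$ is $\mathcal F(Q_z)$-measurable and
$$[F]_p:=\sup_z\Big\|\sup_{Q_z}|F|\Big\|_p<\infty.$$
Set $r_k=M^kr_0$ and $F_0=F$. Applying the step above at the scales $r_k$ defines
$$F_k=F_{k+1}+c_k[F]-L\phi_k.\tag{17}$$
All terms are linear in $F$. If $F$ vanishes on $B_{2r_{k+1}}(x)$ in every realization, then $c_k[F](x)=0$. From now on, constants may depend on $M$.

**Proposition 14.** *Let $0<\alpha<\alpha_p$, and take $M$ so large that $C_1M^{-\alpha_p}\le M^{-\alpha}$. For every source $F$ and every $k\ge0$,*
$$N_{r_k}(F_k)+\sup|c_k[F]|+r_k^{-2}N_{r_k}(\phi_k)\le Cr_k^{-\alpha}[F]_p.$$

*Proof.* By (12) and (10), $N_{r_k}(F_k)\le C^{k+1}[F]_p$. Inserting this in (12) and inducting gives the crude bound
$$|F_k(x)|\le C^{k+1}\Big(\sup_{B_{2r_k}(x)}|F|+[F]_p\Big).\tag{18}$$
The factor $C^{k+1}$ is at most a fixed power of $r_k$.

Use the tilt whose density is proportional to $\sup_{Q_z}|F|^p$. For all $y,z\in\mathbb Z^d$ and all $m$, it gives
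$$\mathbb E\Big[1_{E_r(y)^c}\sup_{Q_z}|F|^p\Big]\le C_mr^{-m}[F]_p^p.$$
Sum this over the polynomially many cubes involved, and use (18) with $m$ large. The last term of (13), for $f=F_k$, is then at most $Cr_k^{-d}[F]_p$. Thus
$$N_{r_{k+1}}(F_{k+1})\le M^{-\alpha}N_{r_k}(F_k)+Cr_k^{-d}[F]_p.$$
Since $\alpha<d$, this gives $N_{r_k}(F_k)\le Cr_k^{-\alpha}[F]_p$. The other two bounds follow from (12). ∎

For a stationary source the $c_k[F]$ are constants, and we define the linear functional
$$\mathfrak m(F)=\sum_{k\ge0}c_k[F].$$

## 6. Proof of Theorem 1

Fix $\beta$ as in the theorem. Choose $\alpha\in(\beta,\alpha_p)$, and then $M$ as in Proposition 14.

**Proposition 15.** *Let $F$ be a stationary source, and let $w\in C^{0,\gamma}(\mathbb R^d)$ be bounded and deterministic. Assume that $\beta\le\gamma$ or that $w$ is constant. If*
$$-Lv=w(\varepsilon x)\big(F-\mathfrak m(F)\big)\ \text{ in }\varepsilon^{-1}U,\qquad v=0\ \text{ on }\partial(\varepsilon^{-1}U),$$
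*then $\big\|\varepsilon^2\sup|v|\big\|_p\le C\varepsilon^\beta[F]_p\|w\|_{C^{0,\gamma}}$.*

*Proof.* Normalize $[F]_p=\|w\|_{C^{0,\gamma}}=1$. Let $n$ be the first index with $r_n\ge1/\varepsilon$, so that $\varepsilon r_k\le C$ for $k\le n$.

Apply (17) to the nonstationary source $G=w(\varepsilon\cdot)F$, obtaining $G_k$ and $\phi_k$. With $\phi=\sum_{k<n}\phi_k$, we have $-L(v-\phi)=G_n+E$, where
$$E(x)=\sum_{k<n}\big(c_k[G](x)-w(\varepsilon x)c_k[F]\big)-w(\varepsilon x)\sum_{k\ge n}c_k[F].$$
Comparison with a paraboloid gives, with all suprema over $\varepsilon^{-1}U$,
$$\varepsilon^2\sup|v|\le2\varepsilon^2\sup|\phi|+C\sup|G_n|+C\sup|E|.$$

By Proposition 14 and (10), $\|\sup|G_n|\|_p\le C\varepsilon^\alpha$. In the same way, since $\beta\le2-d/p$ and $\beta<\alpha$,
$$\big\|\varepsilon^2\sup|\phi|\big\|_p\le C\sum_{k<n}r_k^{-\alpha}(\varepsilon r_k)^{2-d/p}\le C\varepsilon^\beta\sum_kr_k^{\beta-\alpha}\le C\varepsilon^\beta.$$

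The second sum in $E$ is $O(\varepsilon^\alpha)$, and the first vanishes if $w$ is constant. Otherwise fix $x$. Linearity and locality give
$$c_k[G](x)-w(\varepsilon x)c_k[F]=c_k\Big[\big(w(\varepsilon\cdot)-w(\varepsilon x)\big)1_{B_{2r_{k+1}}(x)}F\Big](x).$$
The source in brackets has $[\,\cdot\,]_p\le C(\varepsilon r_k)^\gamma$. By Proposition 14, the first sum in $E$ is therefore at most
$$C\sum_{k<n}r_k^{-\alpha}(\varepsilon r_k)^\gamma\le C\varepsilon^\beta.\qquad∎$$

**Convergence, including the endpoint.** In Proposition 15 we always have
$$\big\|\varepsilon^2\sup|v|\big\|_p\to0\qquad(\varepsilon\to0).\tag{19}$$
For $p>d/2$, apply the proposition with a small positive $\beta$.

For $p=d/2>1$, take $M$ large enough to work for the moment exponent $d$ as well. This is possible because the construction depends on $M$ but not on $p$. Let $F^t$ be $F$ truncated at $\pm t$. Its contribution tends to zero in $L^d(\mathbb P)$, hence in $L^p(\mathbb P)$. By the case $\beta=0$, the contribution of $F-F^t$ is at most $C[F-F^t]_p$, which tends to zero as $t\to\infty$. This proves (19).

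**The effective matrix.** By (M$_p$), $h$ is a stationary source, and so are the entries of $a$. Let $F=h$, or $F=\xi\cdot a\xi$ with $\xi\ne0$. Solve $-Lv=F$ in $B_{3r}$ with zero boundary data.

Applying (19) to $v-\frac12\mathfrak m(F)(9r^2-|x|^2)$ shows that $r^{-2}v(0)\to\frac92\mathfrak m(F)$ in probability. Lemma 8 then gives $\mathfrak m(F)>0$. Hence
$$\bar A=\mathfrak m(a)/\mathfrak m(h)$$
is positive definite, and every entry of $a-h\bar A$ has $\mathfrak m=0$.

**Parts (a)–(c).** The cell equation reads
$$-Lw_{S,R}=(a-h\bar A):S.$$
Proposition 15 with $U=B_1$, $\varepsilon=1/R$ and $w=1$, applied to a basis of matrices $S$, proves (a).

The function $v(x)=\varepsilon^{-2}(u_\varepsilon-u)(\varepsilon x)$ has zero boundary values and satisfies
$$-Lv=(a-h\bar A):D^2u(\varepsilon x).$$
Extend each entry of $D^2u$ to $\mathbb R^d$, preserving its supremum and Hölder seminorm. Proposition 15, applied entry by entry, proves (b). For $d\ge3$ we have $\gamma<d/2$ and $2-d/p<d-d/p$, so $\min\{\gamma,2-d/p\}<\alpha_p$. Part (c) follows from (19).

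**Uniqueness.** The cell solutions for two matrices $\bar A$ and $\bar A'$ differ by $(\bar A-\bar A'):S$ times the zero-boundary solution of $-Lv=h$ in $B_R$. By Lemma 8, $v(0)\ge cR^2$ w.o.p. So at most one symmetric matrix has $X_R\to0$ in probability. In particular, $\bar A$ does not depend on $M$, and it is the matrix of [HM] under their hypotheses.

**Part (d).** For $d\ge5$ we have $p>2$ and $\alpha_p=d/2>2$. Choose $\alpha>2$ and $F=(a-h\bar A):S$. By Proposition 14, the series of stationary fields $\phi=\sum_k\phi_k$ converges locally uniformly, almost surely and in $L^p(\mathbb P)$. In the same sense $F_n\to0$, and $\sum_kc_k[F]=0$. Summing (17) and using interior estimates shows that $\phi$ is regular and $-L\phi=F$. ∎

## 7. Proof of Proposition 3

**Traps.** Fix $q>0$. Let $\{x_i\}$ be a Poisson process of unit intensity, with independent marks $\xi_i\in(0,1]$ satisfying $\mathbb P(\xi_i\le t)=t^q$. Set $A=bI$, where
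$$b(x)=\min\Big\{1,\ \inf_i\big(\xi_i+(|x-x_i|-1)_+\big)\Big\}.$$
The field $b$ is positive, $1$-Lipschitz and $\mathbb R^d$-stationary, with range of dependence $4$. For $0<t<1$ and bounded $V$,
$$\mathbb P\Big(\inf_Vb<t\Big)\le C_Vt^q,\qquad\mathbb P\Big(\sup_{B_{1/2}}b\le t\Big)\ge ct^q.$$
So (M$_p$) holds for every $p<q$, and all hypotheses of [HM] hold if $q>d$.

For large $R$, the ball $B_R$ contains $cR^d$ balls of radius $1/2$ on which the field is independent. With probability at least $c$, we have $b\le R^{-d/q}$ on one of them. For any positive definite $\bar A$ and $S=I/\sqrt d$,
$$\Delta w_{S,R}=d^{-1/2}\big(b^{-1}\operatorname{tr}\bar A-d\big).\tag{20}$$
On that ball the right side is at least $cR^{d/q}$, so $w_{S,R}$ oscillates there by at least $c'R^{d/q}$. Therefore
$$\mathbb P\big(X_R\ge cR^{d/q-2}\big)\ge c.$$

Letting $q\downarrow p$ excludes $\beta>2-d/p$ in (a). It also excludes it in (b), since the cell problem is the case $U=B_1$, $u=\frac12x\cdot Sx$. Letting $q\downarrow d$ gives the claim about Corollary 2. Taking $p<q<d/2$ shows that uniform homogenization can fail when $p<d/2$.

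**Central-limit fluctuations.** This example is essentially the one in [AL, §1.1]. Take $A=bI$ with $b^{-1}=2+\sum_z\sigma_z\varphi(\cdot-z)$. Here the $\sigma_z$ are independent fair signs, and $0\le\varphi\le1$ is a nonzero smooth bump supported in $Q_0$.

Test (20) against $\zeta(x/R)$, where $0\ne\zeta\in C_c^\infty(B_1)$. After integrating by parts, the left side is at most $CR^dX_R$ in absolute value. By Khintchine's inequality, the right side has $L^1(\mathbb P)$ norm at least $cR^{d/2}$. Thus $\mathbb EX_R\ge cR^{-d/2}$.

**Regularity of the data.** Take the periodic field $A=I/(2+\cos2\pi x_1)$, for which $\bar A=I/2$. The functions
$$u=-(2\pi)^{-2}\varepsilon^{2+\gamma}\cos(2\pi x_1/\varepsilon)$$
satisfy $\|D^2u\|_{C^{0,\gamma}}\le C$ and
$$\Delta(u_\varepsilon-u)=\tfrac12\varepsilon^\gamma\cos^2(2\pi x_1/\varepsilon).$$
Testing against a fixed nonnegative bump gives $\sup_U|u_\varepsilon-u|\ge c\varepsilon^\gamma$. So (b), whose constant is uniform in $u$, fails for $\beta>\gamma$. ∎
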